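# The Bateman–Diamond conjecture and the optimal remainder in Beurling's prime number theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a system of Beurling integers satisfies $N(x)=Ax+O(x\exp(-c\log^\beta x))$ with $0<\beta<1$. We prove the prime number theorem with remainder $O(x\exp(-\kappa\log^{\beta/(1+\beta)}x))$, as Bateman and Diamond conjectured in 1969. We also determine the supremum of the admissible $\kappa$, for all $\beta$ and $c$, in terms of a single absolute constant.

## 1. Introduction

A Beurling system is a sequence of real numbers $1<p_1\le p_2\le\cdots\to\infty$, called primes. Their finite products, counted with multiplicity, are the integers. The functions $N,\pi,\psi,\Lambda,\mu,\zeta$ are defined as usual. Assume that

$$N(x)=Ax+O\big(x\exp(-c\log^\beta x)\big),\qquad A,c>0,\quad 0<\beta\le1. \tag{1}$$

Malliavin's problem asks for the best $\alpha$ such that (1) implies, for some $\kappa>0$,

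$$\pi(x)=\operatorname{Li}(x)+O\big(x\exp(-\kappa\log^\alpha x)\big). \tag{2}$$

**Previous results.** For $\beta=1$, Landau [12] obtained $\alpha=1/2$, and Diamond, Montgomery and Vorhauer [6] showed that this is optimal.

For $\beta<1$, the zeta function need not continue beyond $\Re s=1$. Malliavin [13] obtained $\alpha=\beta/10$. The best known exponent is about $\beta/(\beta+6.91)$, by the method of Hall [10]; see [7, Ch. 16]. Bateman and Diamond [1] conjectured that $\alpha=\beta/(1+\beta)$ is admissible. Broucke [2] proved that no larger exponent is. The converse problem, from primes to integers, was settled by Broucke, Debruyne and Vindas [3].

**New results.** Put

$$\kappa(c,\lambda)=\min_{y>0}\Big(cy^\beta+\frac\lambda y\Big)=(1+\beta)\,c^{1/(1+\beta)}\Big(\frac\lambda\beta\Big)^{\beta/(1+\beta)}.$$

**Theorem.** *There is an absolute constant $\lambda_*$, with $1/19<\lambda_*<0.86$, such that the following hold for $0<\beta\le1$, $c>0$ and $\alpha=\beta/(1+\beta)$.*

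*(a) Every system satisfying (1) satisfies (2) for every $\kappa<\kappa(c,\lambda_*)$.*

*(b) Let $\kappa>\kappa(c,\lambda_*)$, and assume $c<1/2$ if $\beta=1$. Then some system satisfies (1) but not (2).*

Part (a) proves the Bateman–Diamond conjecture, with the explicit value $\kappa=\kappa(c,1/19)$. Part (b) shows that the threshold in (a) is exact. The constant $\lambda_*$ is defined by an extremal problem in §2; we do not evaluate it in closed form. We include $\beta=1$ because the proof covers it. For related work on zero-free regions and remainders, see [4, 16].

**Method.** We use the scheme by which Fiori and Jaskari [8], following Ingham and Pintz [15], bound sums over zeros near the 1-line. Each zero is estimated by the zero-free region at its own height, a density estimate controls the number of zeros, and the sum is governed by one critical height.

Here there may be no continuation, and hence no zeros to sum over. We therefore apply the scheme to a *truncated* zeta function. This has no Euler product, but it inherits enough positivity to have both a zero-free region (§3) and a density estimate (§4). Part (a) is proved in §§2–4, and part (b) in §§5–6.

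**Notation.** We write $\hat f(z)=\int_0^\infty f(u)e^{-zu}\,du$, $x^-=\max(0,-x)$ and $R(u)=cu^\beta$. The symbol $*$ denotes convolution on $[0,\infty)$.

If $f$ is holomorphic and nonvanishing in $\Re z>0$, with $|f'/f(z)|\le C/\Re z$, then

$$\log|f(z)/f(1)|\ll_C\log(2+|z|)\qquad(\Re z\ge1/5). \tag{3}$$

To see this, integrate $f'/f$ along the polygon with vertices $1$, $1+|z|$, $1+|z|+i\Im z$, $z$.

## 2. The constant $\lambda_*$

**Definition.** A *model* is a measurable family $(\mu_u)_{u>0}$ of probability measures on $\mathbb R/2\pi\mathbb Z$ with the following property. For each $k\ge1$, the function $g_k(u)=\int e^{-ik\theta}d\mu_u(\theta)$ satisfies
$$\hat g_k(z)=-G_k'(z)/G_k(z)\qquad(\Re z>0),$$
where $G_k$ is entire, $G_k(1)=1$, and

$$|G_k(z)|\le C_k(2+|z|)^{C_k}e^{(\Re z)^-}. \tag{4}$$

Let $\lambda_*$ be the infimum of $-\Re\rho$ over all models and all zeros $\rho$ of $G_1$.

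This definition is in the spirit of the continuous models of Granville and Soundararajan [9]. Since $|g_k|\le1$, each $G_k$ has no zeros in $\Re z>0$ and satisfies (3).

**Lemma 1.** $1/19<\lambda_*<0.86$.

*Proof.* Let $G=G_k$ and $\Re a=1/5$. The differentiated Poisson–Jensen formula, used as in Heath-Brown [11], gives

$$\Re\frac{G'}{G}(a)=\sum_{|\rho-a|<r}\Re(a-\rho)\Big(\frac1{|a-\rho|^2}-\frac1{r^2}\Big)+\frac1{\pi r}\int_0^{2\pi}\cos\theta\,\log|G(a+re^{i\theta})|\,d\theta .$$

Every summand is nonnegative. By (3) on the right semicircle and (4) on the left, the last term is at least $-1/2-o(1)$ as $r\to\infty$. Thus $\Re\hat g_k(a)\le1/2$. If $G_k(\rho)=0$, then moreover $\Re\hat g_k(a)\le1/2-\Re\frac1{a-\rho}$.

Suppose $G_1(-\lambda+i\tau)=0$. We use the classical polynomial
$$P(\theta)=(1+\cos\theta)(1+2\cos\theta)^2=5+8\cos\theta+4\cos2\theta+\cos3\theta .$$
The preceding bounds, with $a=1/5+ik\tau$, give
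$$0\le\int_0^\infty e^{-u/5}\int P(\theta+\tau u)\,d\mu_u(\theta)\,du\le25+\frac{13}2-\frac8{\lambda+1/5}.$$
Hence $\lambda\ge17/315>1/19$.

For the upper bound, take
$$G(z)=2+\int_0^1(1-e^{-zu})u^{-3/2}\,du .$$
It satisfies (4), and $\Re G\ge2$ for $\Re z\ge0$. For $\lambda>0$ we have $G(-\lambda)<2-2\lambda-\lambda^2/3-\lambda^3/15$. So $G$ has a zero in $(-0.86,0)$.

Let $b=\frac12\eta^{1/2}u^{-3/2}1_{(\eta,\infty)}$ and $a=b\,1_{(0,1)}$. As $\eta\to0$, locally uniformly in $\Re z>0$,
$$2\eta^{-1/2}(1-\hat a)\to G,\qquad 2\eta^{-1/2}(1-\hat b)\to2\sqrt{\pi z}.$$
The logarithmic derivatives of the left sides are the transforms of the two functions
$$0\le u\sum_{n\ge1}a^{*n}/n\le u\sum_{n\ge1}b^{*n}/n .$$
By the continuity theorem for Laplace transforms, $G'/G$ and $1/(2z)-G'/G$ are transforms of positive measures. Hence $-G'/G=\hat g$ with $-1/2\le g\le0$. The measures $(1+2g(u)\cos\theta)\,d\theta/2\pi$ form a model, with $G_1=G/G(1)$ and $G_k=1$ for $k\ge2$. ∎

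## 3. A zero-free region for the truncated zeta function

In §§3–4 we assume (1), and $m,n$ run over the Beurling integers. Put
$$E(u)=e^{-u}N(e^u)-A\ll e^{-R(u)},\qquad Z(w)=\zeta(1+w)=(1+w)\Big(\frac Aw+\hat E(w)\Big).$$
For $V\ge1$ define the meromorphic function

$$Z_V(w)=(1+w)\Big(\frac Aw+\int_0^VE(u)e^{-wu}du\Big)=\sum_{n\le e^V}n^{-1-w}+\Big(\frac Aw-E(V)\Big)e^{-wV}. \tag{5}$$

The second equality is partial summation. Since $\sum_{n\le e^V}1/n\ll V$, we have

$$wZ_V(w)\ll V(1+|w|)\,e^{V(\Re w)^-}. \tag{6}$$

Also $Z(\sigma)\asymp1+1/\sigma$ for $\sigma>0$. The Euler product therefore gives, for $\Re w=\sigma>0$,

$$|Z(w)|\ge\frac1{Z(\sigma)}\gg\min(1,\sigma),\qquad \Big|\frac{Z'}Z(w)\Big|\le-\frac{Z'}Z(\sigma)\ll\frac{Z(\sigma/2)}{\sigma Z(\sigma)}\ll\frac1\sigma. \tag{7}$$

**Proposition 2.** *Fix $0<\lambda<\lambda_*$, $0<c_1<c$ and $B\ge1$. If $W$ is sufficiently large and $W\le V\le BW$, then $Z_V$ has no zeros in*
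$$\Re w\ge-\lambda/W,\qquad|\Im w|\le\exp(c_1W^\beta).$$

*Proof.* Let $H=\exp(c_1W^\beta)$ and $\mathcal E=\int_W^\infty|E(u)|\,du$. Then $HW\mathcal E\to0$ as $W\to\infty$.

For $\Re w\ge1/W$ and $|\Im w|\le H$,
$$|Z(w)-Z_V(w)|\le|1+w|\,e^{-W\Re w}\mathcal E\ll H\mathcal E=o(1/W).$$
By (7), there are no zeros in this region.

Suppose that the proposition fails. Then, along a sequence $W\to\infty$, there are zeros $it+z_W/W$ of $Z_V$ with $|t|\le H$, $z_W$ real, and $z_W\to\rho\in[-\lambda,1]$. If $w\ll1/W$, then $wZ_V(w)=A+O(|w|)$ by (5). So we must have $|t|W\to\infty$.

*A normal family.* Fix $k\ge1$. Write $w=ikt+z/W$ and $w_1=ikt+1/W$, and consider the entire function
$$F_k(z)=\frac{wZ_W(w)}{w_1Z(w_1)}.$$
The ratio $w/w_1=1+(z-1)/(1+iktW)$ is $O(1+|z|)$ and tends to $1$ locally uniformly.

For $\Re z\ge1$, (7) and (3) give $Z(w)/Z(w_1)\ll(2+|z|)^C$. For $\Re z>0$,

$$\frac{Z_W(w)-Z(w)}{Z(w_1)}\ll(kH+|z|)\,W\mathcal E=o(1)\,(1+|z|). \tag{8}$$

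So there is an integer $C'\ge1$ such that $F_k(z)\ll_k(2+|z|)^{C'}$ for $\Re z\ge1$, uniformly in $W$.

For each $W$, the function $F_k(z)e^z(z-3)^{-C'}$ is bounded in $\Re z\le1$, by (6). By the Phragmén–Lindelöf principle, it is bounded there by its supremum on $\Re z=1$. Hence $F_k$ satisfies (4), uniformly in $W$.

Pass to a diagonal subsequence on which $F_k\to G_k$ locally uniformly for every $k$. Each $G_k$ satisfies (4), and $G_k(1)=1$ by (8). For bounded $z$ we have $Z_V(w)-Z_W(w)\ll_k H\mathcal E=o(1/W)$, because $V\le BW$. Therefore $Z_V(w)/Z(w_1)\to G_k(z)$ locally uniformly. In particular, $G_1(\rho)=0$.

*The limit is a model.* By (8), $Z(w)/Z(w_1)\to G_k(z)$ locally uniformly in $\Re z>0$. By Hurwitz's theorem, $G_k$ has no zeros there, and so

$$-\frac1W\frac{Z'}Z\Big(ikt+\frac zW\Big)\longrightarrow-\frac{G_k'}{G_k}(z)\qquad(\Re z>0). \tag{9}$$

For $k=0$ the left side tends to $1/z$, since $Z(z/W)/W\to A/z$.

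The left side of (9) equals $\int e^{-zu-ik\theta}\,d\nu_W$. Here $\nu_W$ is the positive measure on $[0,\infty)\times\mathbb R/2\pi\mathbb Z$ that places mass $\Lambda(n)/(nW)$ at $(W^{-1}\log n,\ t\log n)$. By (7), $\int e^{-\sigma u}d\nu_W\ll1/\sigma$ for every $\sigma>0$. Hence a subsequence converges vaguely to a positive measure $\nu$, and all these integrals converge to those of $\nu$.

The case $k=0$ shows that the $u$-marginal of $\nu$ is Lebesgue measure. Disintegrating $d\nu=d\mu_u(\theta)\,du$ gives a model with functions $G_k$. But $G_1(\rho)=0$ and $-\rho\le\lambda<\lambda_*$, a contradiction. ∎

## 4. Proof of part (a)

Fix $0<\lambda<\lambda_*$ and $0<c_1<c$, and write $\kappa=\kappa(c_1,\lambda)$. Let $L=\log x$ be large, and put
$$V_0=L^{1/(1+\beta)},\qquad T=\exp\big(\kappa L^{\beta/(1+\beta)}\big)=e^{\kappa L/V_0}.$$
By the definition of $\kappa$,

$$c_1W^\beta+\lambda L/W\ge\log T\qquad\text{for all }W>0. \tag{10}$$

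Let $V=B_0V_0$, where $B_0\ge\lambda/\kappa$ is fixed and satisfies $c_1(B_0/2)^\beta\ge10\kappa$. Then

$$E(u)\ll T^{-10}\quad(u\ge V/2),\qquad\int_V^\infty u|E(u)|\,du\ll T^{-10}. \tag{11}$$

Let $\mathcal R$ be the rectangle
$$-(\kappa+1)/V_0\le\Re w\le1,\qquad|\Im w|\le T^2+1 .$$
By Proposition 2 with $W=V$, every zero $\rho$ of $Z_V$ in $\mathcal R$ has $\Re\rho<0$. Thus $|\Re\rho|\ll1/V$.

Let $f(w)=wZ_V(w)$ and $|t|\le T^2+1$. We have $|f(1+it)|\gg1+|t|$ by (7) and (11). By (6), $f(w)\ll(1+|t|)e^{4V}$ for $|w-1-it|\le4$. Jensen's inequality and Landau's lemma [14, Lemmas 6.1 and 6.3] show that $f$ has $O(V)$ zeros in $|w-1-it|\le3$, and that

$$\frac{f'}f(w)=\sum_{|\rho-1-it|\le3}\frac1{w-\rho}+O(V)\qquad(|w-1-it|\le2). \tag{12}$$

### Zero density

**Proposition 3.** *$Z_V$ has $O(V^9)$ zeros in $\mathcal R$, counted with multiplicity.*

*Proof.* We use the Halász–Montgomery method. Let $\rho_1,\dots,\rho_J$ be a maximal set of zeros in $\mathcal R$ whose ordinates are at distance at least $V^4$ from $0$ and from each other. The total number of zeros is $O((J+1)V^5)$, so it suffices to prove $J\ll V^4$.

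By (5) and (11), $\sum_{n\le e^V}n^{-1-\rho_j}\ll V^{-4}$. Multiply this by $\sum_{m\le e^V}\mu(m)m^{-1-\rho_j}$, which is $O(V)$. The pairs with $mn\le e^V$ contribute exactly $1$. Let $\sum^*$ denote summation over $m,n\le e^V$ with $mn>e^V$. Then
$$\Big|\sum\nolimits^*\mu(m)(mn)^{-1-\rho_j}\Big|\ge\frac12 .$$
Consequently, for suitable $\xi_j$ of modulus $1$,
$$\frac J2\le\sum\nolimits^*\frac1{mn}\Big|\sum_j\xi_j(mn)^{-\rho_j}\Big| .$$
Put $S(w)=\sum^*(mn)^{-1-w}$. By Cauchy–Schwarz,
$$J^2\le4S(0)\sum_{i,j}|S(\rho_i+\bar\rho_j)| .$$
Both $S(0)$ and the diagonal terms are $O(V^2)$.

For $i\ne j$, the point $w=\rho_i+\bar\rho_j$ satisfies $|\Re w|\ll1/V$ and $V^4\le|w|\ll T^2$. In each pair, either $n>e^{V/2}$ or $n\le e^{V/2}<m$. Fix $m$ in the first case and $n$ in the second. The remaining variable runs over an interval $(e^a,e^V]$ with $V/2\le a\le V$. Subtracting two instances of (5) gives
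$$\sum_{e^a<n\le e^V}n^{-1-w}\ll\frac1{|w|}+|w|VT^{-10}\ll V^{-4}.$$
Hence $S(w)\ll V^{-3}$. Therefore $J^2\ll JV^4+J^2/V$, which gives $J\ll V^4$. ∎

### The explicit formula

Put $\chi_\pm(w)=T\int_0^{1/T}e^{\pm wv}dv$. Then $\chi_\pm(0)=1$, and $\chi_\pm(w)\ll\min(1,T/|w|)$ for $|\Re w|\le1$. For $s(u)=e^{-u}\psi(e^u)$ and $\sigma>0$, Laplace inversion gives

$$T\int_0^{1/T}s(L\pm v)\,dv=\frac1{2\pi i}\int_{(\sigma)}\hat s(w)\chi_\pm(w)e^{wL}\,dw, \tag{13}$$

where $\hat s(w)=-Z'(w)/((1+w)Z(w))$. Since $e^us(u)$ is nondecreasing, the two averages bound $s(L)$ from above and below, up to factors $e^{\pm1/T}$.

By (12), the area integral of $|Z_V'/Z_V|$ over any horizontal slice of $\mathcal R$ of height $1$ is $O(V)$. By averaging we can therefore choose:

- $T'\in[T^2,T^2+1]$ such that $|Z_V'/Z_V|$ has integral $O(V)$ along the segments $\Im w=\pm T'$ of $\mathcal R$;
- $\sigma'\in[-(\kappa+1)/V_0,-\kappa/V_0]$ such that
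$$\int_{-T'}^{T'}\Big|\frac{Z_V'}{Z_V}(\sigma'+iy)\Big|\frac{dy}{1+|y|}\ll V_0V\log T\ll L^3 .$$

Take $\sigma=1/L$ in (13). By (7), the range $|\Im w|>T'$ contributes $O(L/T)$. On the remaining segment, $Z-Z_V$ and its derivative are $O(T^{-8})$ by (11). So (7) gives $Z'/Z-Z_V'/Z_V\ll L^2T^{-8}$ there.

Replace $Z$ by $Z_V$ and move the segment to $\Re w=\sigma'$. The pole at $0$ contributes $1$, and $e^{\sigma'L}\le1/T$. Thus both averages in (13) equal

$$1+O\Big(\frac{L^3}T+\sum_{\rho\in\mathcal R}\frac{e^{L\Re\rho}}{1+|\rho|}\Big), \tag{14}$$

where the sum is over the zeros of $Z_V$.

### The sum over zeros

For a zero $\rho\in\mathcal R$, set
$$W=\max\Big\{\frac{\lambda V_0}\kappa,\ \Big(\frac{\log(1+|\rho|)}{c_1}\Big)^{1/\beta}\Big\}.$$
Then $W\le V\le(B_0\kappa/\lambda)W$, and Proposition 2 gives $\Re\rho<-\lambda/W$.

If $W=\lambda V_0/\kappa$, the term of $\rho$ in (14) is at most $e^{-\kappa L/V_0}=1/T$. Otherwise it is at most $\exp(-\lambda L/W-c_1W^\beta)\le1/T$, by (10). Proposition 3 now yields
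$$\psi(x)-x\ll x(\log x)^9\exp\big(-\kappa(c_1,\lambda)\log^{\beta/(1+\beta)}x\big).$$
Since $c_1$ and $\lambda$ may be taken arbitrarily close to $c$ and $\lambda_*$, partial summation gives part (a). ∎

## 5. Regularizing a model

To turn a model into a prime system, we first make it smooth and reduce it to finitely many harmonics.

**Proposition 4.** *Let $\lambda>\lambda_*$. There exist $K\ge1$, $\delta\in(0,1)$, functions $h_1,\dots,h_K\in C_c^\infty(0,1)$ and smooth functions $g_1,\dots,g_K$ such that:*

1. *$g_k=0$ on $[0,\delta]$, and $|g_k(u)|+|g_k'(u)|\ll e^{-\delta u}$;*
2. *$1+\hat h_k(z)=\exp\int_0^\infty g_k(u)e^{-zu}\,du/u$ for $\Re z\ge0$;*
3. *$1+2\Re\sum_{k\le K}g_k(u)e^{ik\theta}\ge\delta$ for all $u,\theta$;*
4. *$1+\hat h_1$ has a zero with real part greater than $-\lambda$.*

*Proof.* For a weight $e^{bu}$, write
$$\|f\|_1=\int_0^\infty|f(u)|e^{bu}du,\qquad\|f\|_\infty=\operatorname{ess\,sup}|f(u)|e^{bu}.$$
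Then $\|f*g\|_p\le\|f\|_1\|g\|_p$ for $p=1,\infty$. Let $\operatorname{Exp}f=\sum_{n\ge1}f^{*n}/n!$, whose transform is $e^{\hat f}-1$. We have

$$\|\operatorname{Exp}f\|_1\le e^{\|f\|_1},\qquad\|\operatorname{Exp}f\|_\infty\le\|f\|_\infty e^{\|f\|_1}, \tag{15}$$

and $\operatorname{Exp}(f+g)=\operatorname{Exp}f+\operatorname{Exp}g+\operatorname{Exp}f*\operatorname{Exp}g$.

Start with a model for which $G_1(\rho)=0$ and $\Re\rho>-\lambda$. Fix $\varepsilon\in(0,1/4)$ with $(1+2\varepsilon)(\Re\rho-3\varepsilon)>-\lambda$. Let $\eta>0$ be small.

**Step 1: a tail estimate.** Let $g=g_k$, $G=G_k$ and $h=\operatorname{Exp}(g1_{[\eta,\infty)}/u)$. We claim that, with an absolute constant,

$$|h(u)|\ll\eta^{-4}e^{u+(1-u)/\eta}\quad\text{for almost all }u. \tag{16}$$

In this step we use the weight $e^{-u}$. For $a\in\mathbb C$ put $Y_a=\operatorname{Exp}((e^{au}-1)g/u)$. For $\varphi\in C_c^\infty(0,\infty)$, the function $\Phi(a)=\int Y_a\varphi$ is entire.

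If $\Re a\le0$ and $\Re z>0$, then $1+\hat Y_a(z)=G(z-a)/G(z)$. Since $\varphi(0)=0$, it follows that
$$\Phi(a)=\frac1{2\pi i}\int_{(1)}\frac{G(z-a)}{G(z)}\,\hat\varphi(-z)\,dz .$$
By (3) and (4), the right side is entire in $a$, so the identity holds for all $a$. The same bounds show that $e^{-a}\Phi(a)$ has polynomial growth in $\Re a\ge0$.

For $a=i\tau$, the function $(e^{au}-1)g/u$ has $\|\cdot\|_1\le2\log(1+|\tau|)+O(1)$ and $\|\cdot\|_\infty\le|\tau|$. By (15),
$$\Phi(i\tau)\ll(1+|\tau|)^3\int|\varphi(u)|e^u\,du,$$
with an absolute constant. Apply Phragmén–Lindelöf to $e^{-a}\Phi(a)/(1+a)^3$, and then vary $\varphi$. This gives $\|Y_a\|_\infty\ll(1+a)^3e^a$ for $a>0$.

Now take $a=1/\eta$ and
$$f=\frac gu1_{[\eta,\infty)}-\frac{(e^{au}-1)g}u1_{(0,\eta)} .$$
Then $\|f\|_1\le\log(1/\eta)+O(1)$ and $\|f\|_\infty\ll1/\eta$. Moreover,
$$e^{au}h=\operatorname{Exp}\big((e^{au}-1)g/u+f\big)=Y_a+\operatorname{Exp}f+Y_a*\operatorname{Exp}f .$$
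By (15), $\|e^{au}h\|_\infty\ll\eta^{-4}e^{1/\eta}$, which is (16).

**Step 2: finitely many harmonics.** From now on the weight is $e^{\varepsilon u}$, and constants may depend on $\varepsilon$. Let $K=\lceil\eta^{-2}\rceil$, and put
$$\ell_k(u)=\frac{g_k(u)e^{-2\varepsilon ku}}u1_{[\eta,\infty)}(u),\qquad\Theta(u,\theta)=1+2\Re\sum_{k\le K}u\ell_k(u)e^{ik\theta}.$$
For $u<\eta$ we have $\Theta=1$. For $u\ge\eta$, the series over all $k\ge1$ is the Poisson integral of $\mu_u$ at radius $e^{-2\varepsilon u}$, so it is at least $\tanh(\varepsilon u)$. The terms with $k>K$ contribute at most $e^{-2\varepsilon/\eta}/(\varepsilon\eta)$. Hence $\Theta\ge\varepsilon\eta/2$ for small $\eta$.

Let $h_k=\operatorname{Exp}\ell_k$ and $m_k=\operatorname{Exp}(-\ell_k)$. By (15), both norms of each are $O(\eta^{-2})$.

We shall perturb $h_k$ twice. Suppose that $d$ has finite norms and that $\tilde d=d+d*m_k$ satisfies $\|\tilde d\|_1\le1/2$. The logarithmic series gives
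$$h_k+d=\operatorname{Exp}(\ell_k+d+r),\qquad r=d*m_k-\sum_{n\ge2}(-\tilde d)^{*n}/n .$$
Here $\|r\|_1<\infty$, and

$$\|r\|_\infty\le\|d\|_1\|m_k\|_\infty+\|\tilde d\|_1\|\tilde d\|_\infty. \tag{17}$$

**Step 3: compact support.** Take $d=-h_k1_{(1+\varepsilon,\infty)}$. Since $h_k=e^{-2\varepsilon ku}h$, (16) shows that both norms of $d$ are $O(\eta^{-4}e^{-\varepsilon/\eta})$, uniformly in $k$. By (17), replacing every $\ell_k$ by $\ell_k+d+r$ changes $\Theta$ uniformly by at most $\eta^{-O(1)}e^{-\varepsilon/\eta}$. So afterwards $\Theta\ge\varepsilon\eta/3$, for almost all $u$ and all $\theta$.

Before this change,
$$1+\hat h_1(z-2\varepsilon)=G_1(z)\exp\Big(\int_\eta^\infty g_1e^{-u}\frac{du}u-\int_0^\eta g_1(e^{-zu}-e^{-u})\frac{du}u\Big).$$
This holds for $\Re z>0$, and by (16) it continues to $\Re z>1-1/\eta$. On a fixed small circle about $\rho$, the exponential factor has modulus $\gg\eta$, while $\hat d(z-2\varepsilon)\ll\eta^{-4}e^{-\varepsilon/\eta}$. By Rouché's theorem, for small $\eta$ the new function $1+\hat h_1$ has a zero with real part greater than $\Re\rho-3\varepsilon$.

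Fix such an $\eta$, and keep the names $h_k,\ell_k,m_k,\Theta$ for the new functions. The functions $h_k,\ell_k,m_k$ have finite norms, and $h_k$ is supported in $[\eta,1+\varepsilon]$.

**Step 4: smoothing.** Let $\varphi$ be a smooth probability density supported in $(0,\xi)$. Take $d=h_k*\varphi-h_k$ and let $\xi\to0$. Then $\|d\|_1\to0$ and $\|d\|_\infty=O(1)$, so $\|r\|_\infty\to0$ by (17).

We have $h_k=\ell_k+\ell_k*b_k$ with $\|b_k\|_\infty<\infty$. Hence
$$d=(\ell_k*\varphi-\ell_k)+(\ell_k*\varphi-\ell_k)*b_k,$$
and the last term tends to $0$ in $\|\cdot\|_\infty$. Therefore $h_k*\varphi=\operatorname{Exp}\ell_k^\sharp$, where $\|\ell_k^\sharp-\ell_k*\varphi\|_\infty\to0$.

Also $u(\ell_k*\varphi)=(u\ell_k)*\varphi+O(\xi)$. So the new $\Theta$ is uniformly within $o(1)$ of an average of translates in $u$ of the old one, extended by $1$ to $u<0$. For small $\xi<\varepsilon$ it is at least $\varepsilon\eta/4$. By Hurwitz's theorem, a zero with real part greater than $\Re\rho-3\varepsilon$ persists.

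Rename $h_k*\varphi$ as $h_k$, and now set $g_k=u\ell_k^\sharp$. Multiplication by $u$ is a derivation for $*$, so $g_k=uh_k-g_k*h_k$. Thus $g_k$, modified on a null set, is smooth and vanishes near $0$. It also follows that $|g_k|+|g_k'|\ll e^{-\varepsilon u}$.

Finally, with $s=1+2\varepsilon$, replace $h_k(u)$ by $sh_k(su)$ and $g_k(u)$ by $g_k(su)$. The supports of the $h_k$ now lie in $(0,1)$, and the zero is multiplied by $s$. All four properties hold for small $\delta$. ∎

## 6. Proof of part (b)

As in [6] and [2], we insert rescaled copies of one entire function at widely separated heights. Here each copy is accompanied by its harmonics.

Let $\kappa>\kappa(c,\lambda_*)$. Choose $\lambda>\lambda_*$ and $c_2>c$ with $\kappa(c_2,\lambda)<\kappa$. Choose $\sigma_1\in(0,1/2)$ and $\varepsilon>0$ such that
$$c_3:=c_2(1-\varepsilon)-c>0,\qquad\text{and}\qquad\sigma_1>c(1+\varepsilon)\ \text{ if }\beta=1 .$$
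Take the functions of Proposition 4. Put $g_{-k}=\bar g_k$, $h_{-k}=\bar h_k$ and
$$\gamma(v,\theta)=\sum_{0<|k|\le K}g_k(v)e^{ik\theta}.$$

### The primes

The continuation $-\hat h_1'/(1+\hat h_1)$ of $\hat g_1$ has a pole in $\Re z>-\lambda$. Hence $|g_1(v)|\ge e^{-\lambda v}$ for arbitrarily large $v$. Choose a rapidly increasing sequence $v_j$ of such values, and define $U_j,t_j,L_j$ by
$$\lambda v_j=\beta c_2U_j^\beta,\qquad t_j=\exp(c_2U_j^\beta),\qquad L_j=v_jU_j .$$
Then $U_j$ minimizes $c_2U^\beta+\lambda L_j/U$. Consequently,

$$e^{-\lambda v_j}/t_j=\exp\big(-\kappa(c_2,\lambda)L_j^{\beta/(1+\beta)}\big). \tag{18}$$

Define
$$q(u)=1-e^{-u}+\sum_j\gamma(u/U_j,\,t_ju),$$
$$H_j(w)=\prod_{0<|k|\le K}\big(1+\hat h_k(U_j(w-ikt_j))\big),\qquad Q_j=\prod_{i<j}H_i .$$
The $j$th term of $q$ vanishes for $u\le\delta U_j$ and is $O(e^{-\delta u/U_j})$. Let $C_j\ge1$ bound $|Q_j|$ in the strip $-\sigma_1\le\Re w\le1$. It depends only on $v_1,\dots,v_{j-1}$.

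We may therefore choose the $v_j$ successively so large that:

- $U_j\ge1/\sigma_1$, $\ R'(U_j)\le\sigma_1$, and $L_j+2\pi<\delta U_{j+1}$;
- $e^{-u}+\sum_{i<j}|\gamma(u/U_i,t_iu)|$ is at most $\delta/2$ for $u\ge\delta U_j$, and at most $e^{-2\lambda v_j}$ for $u\ge L_j$;
- $C_jU_j\exp(-c_3U_j^\beta)\le2^{-j}$.

Then $0\le q\ll1$, and $q(u)\ge\delta/2$ for large $u$. Put
$$F(x)=\int_0^{\log x}e^uq(u)\,\frac{du}u .$$

Broucke and Vindas [5, Theorem 1.2] proved the following. Let $F$ be nondecreasing, right-continuous and unbounded, with $F(1)=0$ and $F(x)\ll x/\log x$. Then there is a Beurling system with $|\pi(x)-F(x)|\le2$ and
$$\sum_{p\le x}p^{-it}-\int_1^xy^{-it}\,dF(y)\ll\sqrt x+\sqrt{\frac{x\log(|t|+1)}{\log(x+1)}}\qquad(x\ge1,\ t\in\mathbb R).$$

Take such a system for our $F$. By partial summation and property 2 of Proposition 4, for $\Re w>0$,

$$\zeta(1+w)=e^{D(w)}\exp\int_0^\infty q(u)e^{-wu}\frac{du}u=e^{D(w)}\,\frac{1+w}w\prod_jH_j(w). \tag{19}$$

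Here $D$ is holomorphic in $\Re w>-1/2$ and real on the real axis. In the strip $-\sigma_1\le\Re w\le1$ it satisfies $D(w)\ll\sqrt{\log(2+|w|)}$. So $e^{D(w)}\ll(1+|w|)^\varepsilon$ there.

### The integers satisfy (1)

Write $H_j-1=S_j+\tilde S_j$, where $S_j=\sum_k\hat h_k(U_j(w-ikt_j))$ and $\tilde S_j$ collects the products of two or more factors. For $w=\sigma+iy$ in the strip and any fixed $M$,
$$\hat h_k(U_j(w-ikt_j))\ll_Me^{U_j\sigma^-}(1+|y-kt_j|)^{-M}.$$
If $k\ne k'$, one of $|y-kt_j|$ and $|y-k't_j|$ is at least $t_j/2$. Hence, uniformly in $j$,

$$\int_{\mathbb R}|S_j|\,(1+|y|)^{\varepsilon-1}dy\ll t_j^{\varepsilon-1}e^{U_j\sigma^-},\qquad\int_{\mathbb R}|\tilde S_j|\,dy\ll t_j^{-2K}e^{2KU_j\sigma^-}. \tag{20}$$

Also $H_j(0)>0$ and $H_j(0)=1+O(1/t_j)$.

By (19), the function $s(u)=e^{-u}N(e^u)$ has transform
$$\hat s(w)=\frac{e^{D(w)}}w\Big(1+\sum_jQ_j(S_j+\tilde S_j)\Big).$$
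Apply (13) to this $s$, with $\sigma=1$ and $T=e^{R(L)}$. By (20) we may integrate term by term. In each term, move the line to the left of $0$, as specified below. The residues sum to
$$A=e^{D(0)}\prod_jH_j(0)>0 .$$

For the term $1$, use the line $\Re w=-\sigma_1$. The integral is $\ll T^\varepsilon e^{-\sigma_1L}\ll e^{-R(L)}$.

For $Q_jS_j$, use $\Re w=-1/U_j$ if $L\le U_j$, and $\Re w=-\sigma_1$ otherwise. For $Q_j\tilde S_j$, do the same with threshold $2KU_j$. By (20), these two integrals together are
$$\ll C_jU_j\Big(t_j^{\varepsilon-1}e^{-\sigma_1\max(0,L-U_j)}+t_j^{-2K}e^{-\sigma_1\max(0,L-2KU_j)}\Big).$$
By concavity, $R(L)\le R(X)+\sigma_1\max(0,L-X)$ for $X\ge U_j$, and $R(2KU_j)\le2KR(U_j)$. So the last display is
$$\ll C_jU_j\exp(-c_3U_j^\beta)\,e^{-R(L)}\le2^{-j}e^{-R(L)}.$$
Summing over $j$, both averages in (13) equal $A+O(e^{-R(L)})$. Since $N$ is nondecreasing, (1) follows.

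### The primes violate (2)

Put $\Delta(u)=e^{-u}\int_0^ue^vq(v)\,dv-1$. Then $\Delta'+\Delta=q-1$. Since $|\pi-F|\le2$,
$$e^{-u}\psi(e^u)-1=\Delta(u)+O(e^{-u/3}).$$

On the interval $I_j=[L_j,\,L_j+2\pi/t_j]$, the boundedness of the $g_k'$ gives
$$q(u)-1=\gamma(v_j,t_ju)+O\big((t_jU_j)^{-1}+e^{-2\lambda v_j}\big).$$
The error is $o(e^{-\lambda v_j})$, because $e^{-\lambda v_j}=t_j^{-\beta}\ge1/t_j$. Hence
$$\int_{I_j}(\Delta'+\Delta)e^{-it_ju}\,du=\frac{2\pi}{t_j}\big(g_1(v_j)+o(e^{-\lambda v_j})\big).$$
Integration by parts shows that the left side is $O(\max_{I_j}|\Delta|)$. By (18), there are therefore $x_j\to\infty$ with
$$|\psi(x_j)-x_j|\gg x_j\exp\big(-\kappa(c_2,\lambda)\log^{\beta/(1+\beta)}x_j\big).$$

On the other hand, (2) would give $\psi(x)-x\ll x\log x\,\exp(-\kappa\log^{\beta/(1+\beta)}x)$ by partial summation. Since $\kappa>\kappa(c_2,\lambda)$, (2) fails. This proves part (b). ∎
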